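# Shannon inequalities are EXP-complete and submodular width is NEXP-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that four problems about polymatroids are EXP-complete: recognising Shannon inequalities, testing the polymatroid bound of a join query, extending a partial function to a submodular one, and structural implication of conditional independence. We also prove that deciding whether a hypergraph has submodular width at least a given number is NEXP-complete. Unconditionally, none of these problems has a polynomial-time algorithm. The main tool is that polynomially many independence statements can cut out a face of the polymatroid cone that simulates an exponentially large linear system.

## 1. Problems and results

We write unions by juxtaposition. A *polymatroid* on $N$ is a monotone submodular function $h:2^N\to\mathbb R$ with $h(\emptyset)=0$. Put
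$$h(A\mid C)=h(AC)-h(C),\qquad I_h(A;B\mid C)=h(A\mid C)-h(A\mid BC).$$
We say that $h$ *satisfies* a triplet $\sigma=\langle A,B\mid C\rangle$ of disjoint sets if $I_h(\sigma):=I_h(A;B\mid C)=0$.

A *table* is a list of pairs $(Z,c)$ with $Z\subseteq N$ and $c\in\mathbb Z$. A function $h$ *matches it within* $\varepsilon$ if $|h(Z)-c|\le\varepsilon$ for every entry. It *matches* the table if this holds with $\varepsilon=0$.

In the following problems the input lists only the sets that occur.

- **Shannon.** Given a table, is $\sum_{(Z,c)}c\,h(Z)\ge0$ for every polymatroid $h$?
- **Bound.** Given constraints $h(Y_i)-h(X_i)\le c_i$ with $X_i\subseteq Y_i$ and $c_i\ge0$, the *polymatroid bound* is the supremum of $h(N)$ over polymatroids obeying them. Is it at least a given $c$?
- **Extension.** Is a given table matched by a submodular function?
- **Implication.** Does every polymatroid satisfying a list $\Sigma$ of triplets satisfy a triplet $\tau$?

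By Farkas' lemma, Implication is Studený's structural implication [16]. It asks whether $k\sum_{\sigma\in\Sigma}u_\sigma-u_\tau$ is a structural imset for some $k$, where $u_\sigma$ is the semi-elementary imset of $\sigma$.

The *submodular width* of a hypergraph $\mathcal H$ without isolated vertices is [11]
$$\operatorname{subw}(\mathcal H)=\max_h\ \min_{\text{tree decompositions}}\ \max_{\text{bags }B}h(B),$$
where $h$ ranges over polymatroids with $h(e)\le1$ for every edge $e$.

### Previous results

The first four problems are linear programs of exponential size [17, 1, 3], so they lie in $\mathrm{EXP}=\mathrm{DTIME}(2^{\mathrm{poly}})$.

- Hannula [4] studied Shannon, with the same encoding, over other cones. It is coNP-complete over the smaller cone of normal polymatroids and in P over the larger cone of monotone functions.
- The polymatroid bound is computable in polynomial time for acyclic constraints (Ngo [12]) and for simple constraints (Im, Moseley, Ngo and Pruhs [5]). The paper [5] proves NP-hardness of the variant for normal polymatroids. It states as open whether the polymatroid bound itself is computable in polynomial time.
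- Seshadhri and Vondrák [14] characterised submodular extendability by path certificates. Bhaskar and Kumar [2] solved special cases and left the complexity of Extension open.
- Submodular width can be computed from doubly exponentially many linear programs [1]. Lanzinger [7] points out the lack of methods to check or certify it.

I know of no earlier hardness result, even NP- or coNP-hardness, for any of the five problems. Implication for *probability distributions* is undecidable [9], and coNEXP-hard for binary variables [10]. Those results do not apply to the polymatroid cone.

### New results

**Theorem 1.** Shannon, Bound, Extension and Implication are EXP-complete under polynomial-time many-one reductions, even with all numbers in unary. So is Extension when the extension must be a polymatroid.

**Theorem 2.** Given $\mathcal H$ and a rational $w$, deciding $\operatorname{subw}(\mathcal H)\ge w$ is NEXP-complete, and deciding $\operatorname{subw}(\mathcal H)\le w$ is coNEXP-complete. For some polynomial $P$, it is NEXP-hard to distinguish $\operatorname{subw}(\mathcal H)\ge w$ from $\operatorname{subw}(\mathcal H)\le w-1/P(|\mathcal H|)$.

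By the time hierarchy theorem, there is $\delta>0$ such that none of these problems can be decided in time $O(2^{\ell^\delta})$ on inputs of length $\ell$. This settles the questions of [2] and [5].

### Method

Kashimura and Takemura [6] represent a graphical model by adding the imsets of simple decomposable models. The sum selects a face of the cone. The summands supply the required independences, and a perfectly Markov witness shows that the sum implies nothing more.

Our construction resembles this scheme, with a computation in place of a graph. Our summands are semi-elementary imsets, which are the standard imsets of two-clique graphs. Lemma 3 supplies the witnesses. Two-clique triangulations like those of [6, Lemma 3.1] appear in Section 5, where they impose lower bounds on a polymatroid.

Two other precedents deserve credit. Studený [15] used cycles of independence statements to force equalities. Lanzinger, Merkl and Suciu [8] used a different scaffolding to turn one fixed max–min problem into a width.

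## 2. Realising comparisons by a polymatroid

Let $X$ be a set of size $n\ge1$, and let $S$ be a disjoint set of *labels*. A *cube edge* is a pair $(K,Kx)$ with $K\subseteq X$ and $x\in X\setminus K$. The *slope* of a function $f$ on it is $f(Kx)-f(K)$. A *subcube* is an interval $Q=[D,D']$ of $2^X$.

Consider unknown functions $g_a:2^X\to\mathbb R$ for $a\in S$. A *comparison* $(a,b,Q)$, with $a\ne b$, requires $g_b-g_a$ to be nondecreasing on $Q$. It *holds within* $\varepsilon$ if $g_b-g_a$ drops by at most $\varepsilon$ between any $K\subseteq K'$ in $Q$. Its *triplet* is $\langle b,\,D'\setminus D\mid aD\rangle$.

**Lemma 3.** Take a list of comparisons in which no unordered pair of labels occurs twice. Let $N=S\cup X$.

(a) If $h$ is submodular on $N$ and $g_a(K)=h(aK)$, then each comparison holds within $I_h(\sigma)$, where $\sigma$ is its triplet.

(b) Suppose that $(g_a)$ satisfies all comparisons and $|g_a|\le G$ for a positive integer $G$. Then formula (2) below defines a strictly increasing polymatroid satisfying all their triplets.

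*Proof.* (a) For $K\subseteq K'$,
$$(g_b-g_a)(K')-(g_b-g_a)(K)=I_h(a;K'\setminus K\mid bK)-I_h(b;K'\setminus K\mid aK).\tag{1}$$
The first term is nonnegative. If $K,K'\in Q$, the chain rule bounds the second by $I_h(\sigma)$.

(b) For $Q=[D,D']$ define
$$m_Q(K)=\begin{cases}0&K\in Q,\\ |K|&K\not\subseteq D',\\ |K|-n&\text{otherwise.}\end{cases}$$
The second case gives positive values and the third gives negative values. Adding an element to $K$ either keeps the case, leaves the third case, or moves from the first case to the second. So $m_Q$ has slope $0$ on cube edges inside $Q$, and slope in $[1,n+1]$ on all others.

Put $J=(4n+6)G$, $M=4nJ$ and $A=M|N|$. For $T\subseteq S$ and $K\subseteq X$ define
$$\psi_T(K)=\begin{cases}2G|K|&T=\emptyset,\\ g_a(K)&T=\{a\},\\ g_a(K)-4G\,m_Q(K)&T=\{a,b\}\text{ and }(a,b,Q)\text{ is listed},\\ -J|K|&\text{otherwise,}\end{cases}$$
and
$$h(TK)=\psi_T(K)+A(|T|+|K|)-M\binom{|T|}2-M\binom{|K|}2.\tag{2}$$

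We have $h(\emptyset)=0$ and $|\psi_T|\le nJ=M/4$. Adding an element therefore increases $h$ by at least $A-M(|N|-1)-M/2>0$.

For submodularity it suffices to check $h(Zy)+h(Zy')-h(Zyy')-h(Z)\ge0$ for distinct $y,y'\notin Z$. If both lie in $S$, or both in $X$, the binomial terms contribute $M$ and $\psi$ contributes at least $-M$.

In the mixed case only $\psi$ contributes. We must show that on each cube edge, the slope of $\psi_T$ is at most that of $\psi_{T\setminus c}$ for every $c\in T$.

- Singletons have slopes in $[-2G,2G]$, and $\psi_\emptyset$ has slope $2G$.
- Let $T=\{a,b\}$ come from $(a,b,Q)$. Inside $Q$, the slope of $\psi_T$ equals that of $g_a$, which is at most that of $g_b$. On other cube edges it lies in $[-J,-2G]$.
- Every other nonempty $T$ has slope $-J$, and no smaller slope occurs.

Finally, $h(abK)-h(aK)=A-M$ is constant on $Q$. So $h$ satisfies the triplet of $(a,b,Q)$. ∎

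## 3. Simulating an exponentially large linear system

We identify bit strings with sets. Let $V$ be an ordered set with $|V|\ge4$, and call its subsets *addresses*. Two addresses are distinguished:
$$o=\emptyset,\qquad \gamma=00110\cdots0.$$

A *succinct system* is a Boolean circuit that maps each *row name* $u\in\{0,1\}^U$ to four addresses $\alpha_1,\dots,\alpha_4$. The unknown is a function $F:2^V\to\mathbb R$, and row $u$ is the inequality
$$F(\alpha_1)+F(\alpha_2)\ge F(\alpha_3)+F(\alpha_4).$$
Unused row names receive the trivial row, with all four addresses equal to $o$.

A string is *extreme* if it has at most one $1$ or at most one $0$. Restrictions of extreme strings are extreme, and strings beginning with $0011$ are not extreme. A solution $F$ is *tame* if $|F|\le1$ and $F$ vanishes on extreme addresses. The zero function is always a tame solution.

**Theorem 4.** From a succinct system one can compute in polynomial time:

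- a set $N\supseteq V$ and elements $p,q\in N\setminus V$;
- a list $\Sigma$ of triplets;
- polynomially bounded positive integers $\Lambda,G,M$ and $A=M|N|$;
- tables $\mathcal T_1$ and $\mathcal T_{-1}$ of polynomially bounded nonnegative integers, each with a largest entry at $N$.

Write
$$F_h(v)=h(qv)-h(pv),\qquad \beta(i)=A(i+1)-M\binom i2 .$$
Then the following hold.

1. For every submodular $h$, the function $F_h$ violates each row by at most $\Lambda\max_{\sigma\in\Sigma}I_h(\sigma)$.
2. For every tame solution $F$ there is a polymatroid $h^F$ satisfying $\Sigma$ such that, for all $v\subseteq V$,
$$h^F(v)=(A+2G)|v|-M\binom{|v|}2,\quad h^F(pv)=\beta(|v|),\quad h^F(qv)=\beta(|v|)+F(v).$$
3. Let $d=\pm1$. If $F$ is a tame solution with $F(\gamma)=d$, then $h^F$ matches $\mathcal T_d$. If a submodular $h$ matches $\mathcal T_d$ within $\varepsilon$, then $F_h$ violates each row by at most $4\Lambda\varepsilon$, and $|F_h(o)|,\ |F_h(\gamma)-d|\le2\varepsilon$.
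4. Every tame solution with $F(\gamma)\ge0$ equals $F_h$ for some polymatroid $h$ satisfying both $\Sigma$ and $\langle q,\gamma\mid p\rangle$.

*Proof.* **Coordinates.** Prefix all row names by $0011$, and give the trivial row to the remaining names. Let $W=U\cup\{z\}$ with a new bit $z$. Define circuits $\pi_1,\pi_2:2^W\to2^V$ by
$$\pi_1(u,1)=\alpha_1,\quad\pi_2(u,0)=\alpha_2,\quad\pi_1(u,0)=\alpha_3,\quad\pi_2(u,1)=\alpha_4.$$
The system says exactly that $F\circ\pi_1-F\circ\pi_2$ is nondecreasing in $z$. Both circuits send extreme strings to $o$.

Let $X$ be the disjoint union of $W$, $V$ and one variable for each gate, and let $n=|X|$. Tseitin's encoding gives CNF formulas $\Phi_1,\Phi_2$ over $X$ with two properties. Every $w\subseteq W$ extends to an assignment satisfying $\Phi_j$. Every $K$ satisfying $\Phi_j$ has $K\cap V=\pi_j(K\cap W)$. We may assume that no clause contains complementary literals. Let $t_0$ bound the number of clauses in each formula.

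**Two gadgets.** Each gadget joins labels $a,b$ by a path $a=a_0,a_1,\dots,a_t=b$ with fresh inner labels. Write $d_i=g_{a_i}-g_{a_{i-1}}$. Only *facets* are used, that is, subcubes fixing one coordinate. In the converse statements we assume $|g_a|,|g_b|\le1$.

*The gadget $\mathrm{Up}(a,b,Y)$,* for $Y=\{y_1,\dots,y_t\}\subseteq X$, imposes $(a_{i-1},a_i,Q)$ for both facets $Q$ fixing $y_i$.

If these comparisons hold within $\varepsilon$, then $g_b-g_a$ drops by at most $n\varepsilon$ between any $K\subseteq K'$ that agree on $Y$.

Conversely, suppose $g_b-g_a$ is nondecreasing in every coordinate outside $Y$. For $i<t$ set
$$g_{a_i}(K)=g_a(K)-4|K\cap\{y_1,\dots,y_i\}|.$$
Then $d_i$ is constant on its two facets for $i<t$. The function $d_t$ is nondecreasing in every coordinate except possibly $y_t$, since $g_b-g_a$ has slopes at least $-4$. So all comparisons hold.

*The gadget $\mathrm{Eq}(a,b,\Phi)$,* for $\Phi=C_1\wedge\dots\wedge C_t$, imposes both $(a_{i-1},a_i,Q)$ and $(a_i,a_{i-1},Q)$ for each facet $Q$ obtained by making one literal of $C_i$ true.

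Suppose these hold within $\varepsilon$. Comparing two points with their intersection shows that $d_i$ varies by at most $2\varepsilon$ on each such facet. Any two facets of one clause meet, so $d_i$ varies by at most $4\varepsilon$ on the assignments satisfying $C_i$. Hence $g_b-g_a$ varies by at most $4t\varepsilon$ on those satisfying $\Phi$.

Conversely, suppose $g_a=g_b$ wherever $\Phi$ holds. Set $g_{a_i}(K)=g_a(K)$ if $K$ satisfies $C_1,\dots,C_i$, and $g_{a_i}(K)=g_b(K)$ otherwise. Then $d_i=0$ wherever $C_i$ holds, so all comparisons hold.

**The construction.** Take labels $p,q,s_1,s_2$ and the gadgets

- $\mathrm{Up}(p,q,V)$ and $\mathrm{Up}(q,p,V)$;
- $\mathrm{Up}(p,s_j,W)$, $\mathrm{Up}(s_j,p,W)$ and $\mathrm{Eq}(q,s_j,\Phi_j)$, for $j=1,2$;
- $\mathrm{Up}(s_2,s_1,X\setminus z)$.

Replace every comparison $(a,b,Q)$ by $(a,c,Q)$ and $(c,b,Q)$, with a fresh label $c$. Now no pair of labels occurs twice. Solutions extend by $g_c=g_a$, and errors at most double when we pass back. Let $N$ be the ground set of Lemma 3, and let $\Sigma$ be the list of triplets.

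**Part 1.** Let $g_a(K)=h(aK)$ and $\varepsilon=2\max_\sigma I_h(\sigma)$. By Lemma 3(a), all gadget comparisons hold within $\varepsilon$. Put $f_j(w)=(g_{s_j}-g_p)(w)$ for $w\subseteq W$. The pairs of opposite Up gadgets give
$$|(g_q-g_p)(K)-F_h(K\cap V)|\le n\varepsilon,\qquad |(g_{s_j}-g_p)(K)-f_j(K\cap W)|\le n\varepsilon.$$
With the Eq gadget, this shows that $f_j-F_h\circ\pi_j$ varies by at most $4(n+t_0)\varepsilon$ on $2^W$. By the last gadget, $f_1-f_2$ drops by at most $n\varepsilon$ when $z$ is added. So each row is violated by at most $9(n+t_0)\varepsilon$. Take $\Lambda=18(n+t_0)$.

**Part 2.** Set
$$g_p=0,\qquad g_q(K)=F(K\cap V),\qquad g_{s_j}(K)=F(\pi_j(K\cap W)).$$
These functions meet the converse hypothesis of every gadget. Fill in the other labels as above. All the functions are bounded by $G=5n$. Let $h^F$ be given by (2).

**Part 3.** Each value $g_a(K)$ is determined by $K$ and by $g_q(K),g_{s_1}(K),g_{s_2}(K)$. These three numbers vanish when $K$ is extreme. The bottom and top of a facet are extreme. So the values of $h^F$ on the four sets occurring in $I_h(\sigma)$, for $\sigma\in\Sigma$, do not depend on $F$. Nor do its values on $\emptyset$ and $N$.

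Let $\mathcal T_d$ list these values, which can be computed from $h^0$. Add the entries
$$(p,\beta(0)),\quad(q,\beta(0)),\quad(p\gamma,\beta(2)),\quad(q\gamma,\beta(2)+d).$$
All entries lie in $[0,h^0(N)]$, because $h^0$ is integral and strictly increasing. Since $h^0$ satisfies $\Sigma$, matching within $\varepsilon$ forces $I_h(\sigma)\le4\varepsilon$ for all $\sigma\in\Sigma$. Now apply parts 1 and 2.

**Part 4.** After the subdivision, the pair $\{p,q\}$ is unused. Add the comparison $(p,q,[\emptyset,\gamma])$, whose triplet is $\langle q,\gamma\mid p\rangle$. It holds because $F(\gamma)\ge0$ and all proper subsets of $\gamma$ are extreme. Apply Lemma 3(b). ∎

## 4. Proof of Theorem 1

Fix a language $\mathcal L\in\mathrm{EXP}$ and an input $\omega$. Since EXP is closed under complement, we may reduce either $\mathcal L$ or its complement.

### Horn rules

Take the usual exponentially large tableau of a deterministic one-tape machine for $\mathcal L$. Its first row and boundary columns are known. Every other entry is a fixed function $\delta$ of the three entries above it. One fixed entry records acceptance.

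Use an atom $o$ for "true". Use atoms $[t,j,a]$ for "entry $(t,j)$ is $a$", and $[t,j,a,b]$ for "entries $(t,j-1)$ and $(t,j)$ are $a$ and $b$". The rules are $[t,j,a]\leftarrow o,o$ for the known entries, and
$$[t,j,a,b]\leftarrow[t,j-1,a],\,[t,j,b],\qquad [t+1,j,\delta(a,b,c)]\leftarrow[t,j,a,b],\,[t,j+1,c].$$
Exactly the true atoms are derivable from $o$. Give the three kinds of atom the *levels* $0$, $2t+1$ and $2t+2$.

Let $\gamma_0$ be the atom expressing acceptance. Choose a polynomially bounded $k\ge1$ such that its level is at most $2^k$. Add atoms $\gamma_1,\dots,\gamma_k$ of increasing levels, with rules $\gamma_i\leftarrow\gamma_{i-1},o$.

Encode the atoms as addresses so that $o=\emptyset$, $\gamma_k=\gamma$, and every atom other than $o$ begins with $0011$. With $t$ and $j$ in binary, a circuit constructible in polynomial time lists the rules. Each head has larger level than its two premises, and $\gamma$ is derivable if and only if $\omega\in\mathcal L$.

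### The sum system

For each rule $\alpha\leftarrow\alpha',\alpha''$ take the row
$$F(\alpha')+F(\alpha'')\ge F(\alpha)+F(o).$$
If $\omega\in\mathcal L$, induction on derivations gives $F(\gamma)\le F(o)$ for every solution. If $\omega\notin\mathcal L$, the indicator of the underivable atoms is a tame solution with $F(\gamma)=1$. Apply Theorem 4 to this system.

**Extension.** By part 3, if $\omega\notin\mathcal L$ then a polymatroid matches $\mathcal T_1$. If $\omega\in\mathcal L$ then no submodular function does. This proves both versions.

**Bound.** Let $c_N$ be the entry of $\mathcal T_1$ at $N$. For each entry $(Z,c)$ impose
$$h(Z)-h(\emptyset)\le c,\qquad h(N)-h(Z)\le c_N-c.$$
A polymatroid obeys these constraints and has $h(N)\ge c_N$ exactly when it matches $\mathcal T_1$. The feasible set is compact. So the bound is at least $c_N$ if and only if $\omega\notin\mathcal L$.

**Implication.** Take the premises $\Sigma\cup\{\langle q,\gamma\mid p\rangle\}$ and the conclusion $\tau=\langle p,\gamma\mid q\rangle$. Under the premises, (1) gives $I_h(\tau)=F_h(\gamma)-F_h(o)$. If $\omega\in\mathcal L$, part 1 forces this nonnegative number to be $0$. Otherwise part 4 gives a polymatroid for which it is $1$.

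### The mean system

For Shannon we must keep the coefficients small, and errors in the sum system can double at every level. We therefore use the rows
$$F(\alpha')+F(\alpha'')\ge F(\alpha)+F(\alpha).$$
Apply Theorem 4 to this system, and consider the inequality
$$F_h(\gamma)-F_h(o)\le2\Lambda\sum_{\sigma\in\Sigma}I_h(\sigma).\tag{3}$$
It has polynomially many terms and polynomially bounded integer coefficients.

Suppose $\omega\notin\mathcal L$. Put $F(\alpha)=2^{-\mathrm{level}(\alpha)}$ on underivable atoms and $F=0$ elsewhere. A rule with an underivable head has an underivable premise of smaller level, so $F$ is a tame solution. Since $F(\gamma)>0$, the polymatroid $h^F$ violates (3).

Suppose $\omega\in\mathcal L$, and let $h$ be any polymatroid. Put $\eta=\Lambda\sum_\sigma I_h(\sigma)$ and $F=F_h-F_h(o)$. By part 1, each rule gives
$$F(\alpha)\le\tfrac12\bigl(F(\alpha')+F(\alpha'')+\eta\bigr).$$
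By induction, $F(\alpha)\le\mathrm{level}(\alpha)\,\eta$ for derivable $\alpha$. In particular $F(\gamma_0)\le2^k\eta$. Then $F(\gamma_i)\le\frac12(F(\gamma_{i-1})+\eta)$ gives $F(\gamma)\le2\eta$, which is (3).

So (3) is a Shannon inequality if and only if $\omega\in\mathcal L$. This proves Theorem 1. ∎

The reduction to Bound uses an exact threshold. Computing polynomially many digits is also hard.

**Proposition 5.** Approximating the polymatroid bound to additive error $2^{-b}$, with $b$ given in unary, is PSPACE-hard.

*Proof.* Take as atoms $o$, $\gamma$ and the at most $2^k$ configurations of a deterministic polynomial-space machine. Use rules $\alpha\leftarrow\alpha',o$ leading from $o$ to the initial configuration, from each configuration to its successor, and from accepting configurations to $\gamma$. Form the sum system and the instance of Bound above.

On rejection the bound is $c_N$. On acceptance, a feasible $h$ with $h(N)=c_N-\varepsilon$ matches $\mathcal T_1$ within $\varepsilon$. Adding the rows along the computation gives $1-4\varepsilon\le4\Lambda(2^k+1)\varepsilon$. Hence $\varepsilon\ge2^{-\mathrm{poly}}$. ∎

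## 5. Proof of Theorem 2

**Upper bound.** Every tree decomposition is refined by one arising from an elimination ordering of the vertices. Guess one bag for each of the exponentially many orderings. Then use linear programming to maximise the least value of $h$ on the guessed bags. The largest optimum over all guesses is the submodular width, as in [1]. So both "$\operatorname{subw}\ge w$" and "$\operatorname{subw}>w$" are in NEXP.

It remains to prove the gap statement, which implies both hardness claims. We reduce from Succinct 3SAT, which is NEXP-complete [13]. Its input is a circuit that outputs the three literals of a clause from the clause's number. The variables are indexed by $i\in\{0,1\}^s$, with $s\ge1$.

Below, $\approx$ and $\lesssim$ mean equality and inequality up to an error of $\varepsilon$ times a fixed polynomial in the input length. "Small $\varepsilon$" means that $\varepsilon$ is at most a suitable inverse polynomial.

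### 5.1 A table with exponentially many disjunctions

Let $|V|=2s+5$ and $m=s+2$. A *middle pair* is a pair $v\subset v'\subseteq V$ with $|v|=m$ and $|v'|=m+1$.

**Lemma 6.** One can compute in polynomial time a set $N_1\supseteq V$, a set $C\subseteq N_1\setminus V$, a table $\mathcal T$ with an entry at $N_1$, and a function
$$\beta'(i)=c_0+A(i+1)-M\binom i2 .$$
All table entries and $c_0,A,M$ are polynomially bounded nonnegative integers, with $M\ge1$ and $A>Mm$. Writing $\Delta_h(v)=h(Cv)-\beta'(|v|)$, the following hold.

(a) If the formula is satisfiable, some polymatroid $h$ matches $\mathcal T$, has $\Delta_h\in\{0,-1\}$, and has $\Delta_h=0$ on at least one member of every middle pair.

(b) Suppose the formula is unsatisfiable and a polymatroid $h$ matches $\mathcal T$ within a small $\varepsilon$. Then $\Delta_h\le1/8$ everywhere, and $\Delta_h\le-1/8$ on both members of some middle pair.

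*Proof.* Encode the two literals of variable $i$ by the addresses $0011\,i\,\bar i\,0$ and $0011\,i\,\bar i\,1$, where $\bar i$ is the bitwise complement. They form a middle pair, and no other middle pair consists of two literals. Take the rows
$$\begin{aligned}
F(o)+F(o)&\ge F(v)+F(o)&&\text{for every address }v,\\
F(o)+F(\gamma)&\ge F(\ell)+F(\neg\ell)&&\text{for every literal }\ell,\\
F(\ell_1)+F(\ell_2)&\ge F(\neg\ell_3)+F(\gamma)&&\text{for every clause }\ell_1\vee\ell_2\vee\ell_3.
\end{aligned}$$
Apply Theorem 4. The table $\mathcal T_{-1}$ controls the differences $h(qv)-h(pv)$. We also need to fix the exponentially many values $h(pv)$.

**The table.** Let $Y=V\cup\{p\}$. By part 2, for $Z\subseteq Y$,
$$h^F(Z)=\sum_{y\in Z}a_y-\sum_{e\subseteq Z}\mu_e ,$$
where $e$ ranges over two-element sets. Here $a_p=A$, and for $x,x'\in V$ we have $a_x=A+2G$, $\mu_{px}=2G$ and $\mu_{xx'}=M$.

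Add a set $T$ of new elements $t_e$, one for each pair $e\subseteq Y$. For $Z\subseteq Y$ and $T'\subseteq T$ define
$$\varphi(ZT')=\sum_{y\in Z}a_y+\sum_{t_e\in T',\ e\not\subseteq Z}\mu_e .$$
This is a modular function minus a nonnegative combination of the supermodular indicators of "contains $e\cup\{t_e\}$". So it is submodular. It is monotone because $a_y-\sum_{e\ni y}\mu_e=h^0(y\mid Y\setminus y)\ge0$. Also $\varphi(ZT)=\varphi(T)+h^F(Z)$.

Put $N_1=NT$, $C=qT$ and $c_0=\varphi(T)$. Order $T$, and let $T_j$ be its first $j$ elements, for $0\le j\le|T|$. The table $\mathcal T$ consists of

- the entries $(ZT,c+c_0)$ for $(Z,c)\in\mathcal T_{-1}$;
- the values of $\varphi$ on all sets $ZT_j$ with $Z\subseteq Y$ and either $|Z|\le2$ or $|Y\setminus Z|\le1$.

**Part (a).** Fix a satisfying assignment. Let $F=-1$ on $\gamma$ and on the false literals, and $F=0$ elsewhere. This is a tame solution, and it vanishes on a member of every middle pair. Define
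$$h(Z)=\begin{cases}\varphi(Z)&Z\subseteq YT,\\ c_0+h^F(Z\setminus T)&\text{otherwise.}\end{cases}$$
The two formulas agree when $T\subseteq Z\subseteq YT$. So $h$ matches $\mathcal T$, and $\Delta_h=F$.

To see that $h$ is a polymatroid, consider the lattice $\mathcal D=[\emptyset,YT]\cup[T,N_1]$. On each of the two intervals, $h$ is monotone and submodular. Let $Z\subseteq YT$ and $Z'\supseteq T$. If $Z\subseteq Z'$, then $h(Z)\le h(ZT)\le h(Z')$. In general, with $Z''=Z\cap Z'$,
$$h(Z)-h(Z'')\ge h(ZT)-h(Z''T)\ge h(ZZ')-h(Z'),$$
by submodularity in the first interval and then in the second. So $h$ is monotone and submodular on $\mathcal D$.

For any $Z\subseteq N_1$ we have $h(Z)=h(\bar Z)$, where $\bar Z$ is the least member of $\mathcal D$ containing $Z$. Hence $h$ is monotone, and
$$h(Z)+h(Z')\ge h(\bar Z\cup\bar Z')+h(\bar Z\cap\bar Z')\ge h(Z\cup Z')+h(Z\cap Z').$$

**Part (b).** We first show that $h(ZT)\approx\varphi(ZT)$ for all $Z\subseteq Y$. Subadditivity gives
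$$h(Y)-\sum_{y\in Y\setminus Z}h(y)\le h(Z)\le\sum_{y\in Z}h(y),$$
so $h(Z)\approx\sum_{y\in Z}a_y$.

Let $t_e$, with $e=\{x,y\}$, be the $j$th element of $T$. The function $Z\mapsto h(t_e\mid ZT_{j-1})$ is nonincreasing. By the table it is $\approx\mu_e$ at $\emptyset$, $Y\setminus x$ and $Y\setminus y$, and it is $\approx0$ at $e$ and $Y$. So it is $\approx\mu_e$ whenever $e\not\subseteq Z$, and $\approx0$ otherwise. Summing over $j$ proves the claim.

The polymatroid $h'=h(\cdot\mid T)$ on $N$ matches $\mathcal T_{-1}$ within $2\varepsilon$. Let $F=F_{h'}$. The claim gives $\Delta_h\approx F$. By part 3 of Theorem 4, $F(o)\approx0$, $F(\gamma)\approx-1$, and all rows hold approximately. In particular $F\lesssim0$.

Suppose every variable has a literal with $F\ge-1/4$. Declare one such literal true for each variable. Every false literal then has $F\lesssim-3/4$. Some clause has three false literals, and its row gives $-5/4\lesssim-3/2$. This is impossible for small $\varepsilon$. So both literals of some variable have $F<-1/4$, and (b) follows. ∎

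### 5.2 The hypergraph

Put $r=A-Mm>0$ and $\kappa=\beta'(m)-rm$. The increment of $\beta'(i)-ri$ from $i$ to $i+1$ is $M(m-i)$. Hence:

- $\beta'(i)-ri=\kappa$ for $i\in\{m,m+1\}$;
- $\beta'(i)-ri\le\kappa-1$ for all other $i$;
- $\beta'(i)-ri\ge1$ for $0\le i\le m$.

Choose a polynomially bounded even integer $k$ that is at least $3r$, at least $\kappa$, and at least twice every entry of $\mathcal T$. We scale polymatroids by $k$, so the edge constraints become $h(e)\le k$.

Add two new elements to $N_1$, obtaining $N_2$, and add the entry $(N_2,k)$ to the table. Let $L$ be the disjoint union of $N_2$, two pairs $D_0,D_1$, and *pad groups* $P_0$, $P_1$ and $P_x$ for $x\in V$. Each pad group $P$ has $2k$ ordered elements, and $P[i]$ denotes the first $i$ of them.

The other vertices form a set $R$, partitioned into blocks $R_j$. Each block has a neighbourhood $B_j\subseteq L$.

| Block | Number of vertices | Neighbourhood |
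|---|---|---|
| a *test* for each pad group $P$ | $2\lvert L\rvert$ | $D_0\cup P$ |
| a *test* for each entry $(Z,c)$ | $2\lvert L\rvert$ | $D_0\cup Z\cup P_0[2k-c]$ |
| a *step* for each $x\in V$ | $2$ | $B_x=D_1\cup P_1[k-\kappa]\cup C\cup\{x\}\cup P_x[k-r]$ |
| one *exit* | $2\lvert L\rvert$ | $\bigcup_{x\in V}B_x$ |

The hypergraph $\mathcal H$ has the following edges.

- All pairs inside $L$, all pairs inside $R$, and all pairs joining $R_j$ to $B_j$.
- The set $Z\cup P_0[k-c]$, for each entry $(Z,c)$.
- For each pad group, its halves $E=P[k]$ and $E'=P\setminus E$, and the sets $E-e+e'$ and $E'-e'+e$ for all $e\in E$, $e'\in E'$.

It has polynomial size. Put $\rho=k|R|/2$. The threshold will be $w=(\rho+3k)/k$.

For an ordering $j_1,\dots,j_b$ of the blocks, define
$$\Omega_t=B_{j_1}\cup\dots\cup B_{j_t}\cup R_{j_t}\cup\dots\cup R_{j_b}.$$

**Lemma 7.** For every ordering, $\Omega_1,\dots,\Omega_b,L$ is a path decomposition of $\mathcal H$. For every tree decomposition, there is an ordering for which each $\Omega_t$ lies in a bag.

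*Proof.* The first statement follows directly from the list of edges.

For the second, the cliques $R$ and $L$ lie in bags. Consider the path from a bag containing $R$ to a bag containing $L$. Each vertex of $R$ occupies an initial segment of this path, and each vertex of $L$ occupies a final segment.

Let $d_j$ be the last position whose bag contains all of $R_j$. Choose $x\in R_j$ whose segment ends there, and let $y\in B_j$. The subtrees of $x$ and $y$ and the path meet pairwise. By the Helly property they share a node, at a position at most $d_j$. Thus the bag at $d_j$ contains $B_j$. Ordering the blocks by nondecreasing $d_j$ proves the claim. ∎

### 5.3 Satisfiable formulas

Take $h$ from Lemma 6(a). Extend it by a direct sum with a modular function having these weights:

- $k/2$ and $k/2-h(N_1)$ on the two elements of $N_2\setminus N_1$;
- $1$ on each pad;
- $k/2$ on each vertex of $D_0\cup D_1\cup R$.

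Every singleton has value at most $k/2$, and every edge has value at most $k$.

For $v\subseteq V$ write $B_v=\bigcup_{x\in v}B_x$. If $|v|=t\ge1$, then
$$h(B_v)-k(t-1)=3k+\bigl(\beta'(t)-rt-\kappa\bigr)+\Delta_h(v).\tag{4}$$
We show that every ordering has a set $\Omega_t$ of value at least $\rho+3k$.

*Case 1: the first $m+1$ blocks are steps.* The first $m$ and the first $m+1$ of them index a middle pair. For one $t\in\{m,m+1\}$, the corresponding set $v$ has $\Delta_h(v)=0$. By (4),
$$h(\Omega_t)=\rho-k(t-1)+h(B_v)=\rho+3k.$$

*Case 2: a test or exit block $j$ follows exactly $t\le m$ initial steps.* Let $v$ index those steps. Then
$$h(\Omega_{t+1})=\rho-kt+h(B_v\cup B_j).$$

Suppose $t=0$. A test has $h(B_j)=3k$, and the exit has $h(B_j)\ge k+3(k-r)\ge3k$.

Suppose $t\ge1$. By (4), $h(B_v)-kt\ge2k-\kappa\ge k$. So it suffices that $B_j$ adds at least $2k$ to $h(B_v)$. A test adds $D_0$ and at least $k$ new pads, because $B_v$ avoids $P_0$ and uses at most $k$ pads of any group. The exit adds $(|V|-t)(k-r)\ge3(k-r)\ge2k$ new pads.

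By Lemma 7, $\operatorname{subw}(\mathcal H)\ge w$.

### 5.4 Unsatisfiable formulas

Let $h$ be a polymatroid with $h(e)\le k$ on all edges. Suppose that every tree decomposition has a bag of value at least $\rho+3k-\varepsilon$. We derive a contradiction for small $\varepsilon$.

**The tests.** Subadditivity gives $h(R_j)\le k|R_j|/2$ and $h(L)\le k|L|$. So a set disjoint from some test or exit block has value at most $\rho$.

For a test $j$, the two sets $R\cup B_j$ and $(R\setminus R_j)\cup L$ form a tree decomposition. The second has value at most $\rho$, so $h(B_j)\ge3k-\varepsilon$. Since $h(D_0)\le k$, we get
$$h(P)\ge2k-\varepsilon,\qquad h(Z\cup P_0[2k-c])\ge2k-\varepsilon\tag{5}$$
for every pad group $P$ and every entry $(Z,c)$.

**The pads.** By (5), two complementary edges of a pad group each have value $\approx k$, and their mutual information is $\approx0$. For $e\in E$ and $e'\in E'$,
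$$\begin{aligned}I_h(e;P\setminus e)&=I_h(e;E\setminus e)+I_h(e;E'\mid E\setminus e)\\&\le I_h(E'-e'+e;\,E-e+e')+I_h(E;E')\approx0.\end{aligned}$$
The same holds for $e'$. Hence $h(Z)\approx\sum_{e\in Z}h(e)$ for all $Z\subseteq P$.

Comparing $E$ with $E-e+e'$ gives $h(e)\approx h(e')$. Since $h(E)\approx h(E')\approx k$, every pad has value $\approx1$. So $h(Z)\approx|Z|$ for all $Z\subseteq P$.

**The table.** For an entry $(Z,c)$, its edge and (5) now give
$$c\lesssim h(Z\mid P_0[2k-c])\le h(Z\mid P_0[k])\le h(Z\mid P_0[k-c])\lesssim c.$$
For the entry $(N_2,k)$ we also have $h(N_2)\le k$, so $I_h(N_2;P_0[k])\approx0$. It follows that $h(Z)\approx h(Z\mid P_0[k])\approx c$ for every entry. Thus Lemma 6(b) applies to $h$ on $N_1$.

**A decomposition with no large bag.** Take a maximal chain $\emptyset=v_0\subset\dots\subset v_{|V|}=V$ through the middle pair of Lemma 6(b). Order the steps along this chain, then place the exit, then the tests. For $1\le t\le|V|$, subadditivity gives
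$$h(\Omega_t)\lesssim\rho+3k+\bigl(\beta'(t)-rt-\kappa\bigr)+\Delta_h(v_t)\le\rho+3k-\tfrac18 .$$
Indeed, for $t\in\{m,m+1\}$ the bracket is $0$ and $\Delta_h(v_t)\le-1/8$. For other $t$ the bracket is at most $-1$ and $\Delta_h(v_t)\le1/8$.

The next bag $\Omega_{|V|+1}$ is contained in $\Omega_{|V|}$. All later bags avoid the exit block and have value at most $\rho$. For small $\varepsilon$, no bag reaches $\rho+3k-\varepsilon$, a contradiction.

Therefore $\operatorname{subw}(\mathcal H)\le w-\varepsilon/k$ for an inverse polynomial $\varepsilon$. Together with Section 5.3, this proves Theorem 2. ∎

**Scope.** The reduction uses unbounded $w$ and unbounded edge size. It does not determine the complexity for fixed $w$, for graphs, or for constant-factor approximation.
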